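\documentclass{amsproc}
\usepackage{amssymb}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}

\newtheorem{defi}{Definition}[section]
\newtheorem{theo}[defi]{Theorem}
\newtheorem{co}[defi]{Corollary}
\newtheorem{pr}[defi]{Proposition}
\newtheorem{re}[defi]{Remark}

\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\FF}{\mathbb F}
\newcommand{\OO}{\mathcal O}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Fr}{\operatorname{Fr}}

\begin{document}

\title[Fixed points of a $p$-group]{The set of fixed points of a
$p$-group in characteristic $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a finite $p$-group and $K$ an algebraically closed field of
characteristic $p$. We prove that if $G$ acts on a smooth projective
separably rationally connected variety, then its set of fixed points is
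rationally chain connected. Over $\FF_q$, the number of rational fixed
points is congruent to $1$ modulo $q$. We also prove that if $G$ acts on
$K^n$, then every component of its set of fixed points is $K$-uniruled.
This establishes a conjecture of Jelonek and Laso\'n for all unipotent
groups, connected or not.
\end{abstract}

\maketitle

\section{Introduction.}

The set $\Fix(G)$ of fixed points of a \emph{connected} unipotent group $G$
is very special. On a connected complete variety it is connected
\cite{hor}. For a non-trivial action on an irreducible affine variety it
has no isolated points \cite{b-b}, and Jelonek and Laso\'n \cite{jl} showed
that it is covered by polynomial curves. They conjectured that, for any
algebraic group acting effectively on $K^n$, each component of $\Fix(G)$ is
a point or is $K$-uniruled.

In characteristic $p$ the finite $p$-groups are unipotent too, but their
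orbits supply no curves, and much less is known. Koll\'ar deduced from the
theorem of de Jong and Starr \cite{djs} that an automorphism of order $p$
of a separably rationally connected variety has a fixed point (see
\cite{deb}, and \cite{hau} for numerical criteria). Smith theory restricts
the mod $p$ cohomology of $\Fix(G)$ (see \cite{ser2}), and there are
detailed results for K3 surfaces \cite{dk}, \cite{il}.

We show that the rational curves in $\Fix(G)$ can be obtained from those of
the ambient variety. First, the conjecture of Jelonek and Laso\'n holds for
every unipotent group (Theorem \ref{affine}), although it fails for
solvable groups (Remark \ref{solv}). Second, on a smooth projective
separably rationally connected variety $X$, any two fixed points of a
$p$-group are joined by a chain of pointwise fixed rational curves (Theorem
\ref{chains}). This applies to smooth rational varieties and, by
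\cite{zhu}, to general Fano hypersurfaces. Third, if $X$ and the action are
defined over $\FF_q$, then
$$\#\Fix(G)(\FF_q)\equiv 1 \pmod q$$
(Theorem \ref{count}). For trivial $G$ this is a case of Esnault's theorem
\cite{esn}. For general $G$ the set $\Fix(G)$ can be singular and
reducible, and her theorem combined with counting orbits gives the
congruence only modulo $p$.

All three proofs use a family of $G$-covers modelled on
$w^p-w=\lambda f(t)$. At $\lambda=0$ the cover splits, so any curve in $X$
gives an equivariant curve. If the curve is sufficiently free, it deforms
with $\lambda$. As $\lambda\to\infty$ the cover becomes inseparable, and
the relevant part of the limit is fixed pointwise. The use of Frobenius to
increase positivity comes from Mori \cite{mori}, and the use of Deligne's
integrality theorem follows Esnault.

\section{Preliminaries.}

Unless stated otherwise, $K$ is algebraically closed of characteristic
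$p>0$ and $G$ is a finite $p$-group. Varieties are reduced and
quasi-projective, but may be reducible. The set $\Fix(G)$ has its reduced
structure.

A \emph{polynomial curve} is the image of a non-constant morphism from
$\A^1$. An irreducible affine variety is \emph{$K$-uniruled} if the points
of a dense open subset lie on polynomial curves of bounded degree contained
in the variety. The same is then true for all points
\cite[Proposition 2.4]{jl}. A morphism $\gamma$ from $\PP^1$ to the smooth
locus of $X$ is \emph{very free} if $\gamma^*T_X$ is ample. A smooth
connected projective variety is \emph{separably rationally connected} if it
carries a very free curve. Any two of its points then lie on such a curve
\cite[IV.3.9]{kol}.

Fix a connected \'etale $G$-cover $\Spec A\to\A^1=\Spec K[z]$; one exists
for every $p$-group (see \cite{ser1}). Let $C$ be its smooth completion,
and fix a point of $C$ over $z=0$. Every proper subgroup of $G$ lies in a
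normal subgroup of index $p$, and the corresponding subcover has the form
\begin{equation}\label{as}
w^p-w=R(z),\qquad R\in K[z],\quad p\nmid\deg R.
\end{equation}
Such a cover ramifies at infinity. Hence $C$ has a single point $c_\infty$
over $z=\infty$, and it is fixed by $G$.

Choose $\theta\in A$ with $\sum_g g\theta=1$. Each fibre $A/(z-a)$ is
isomorphic to $K[G]$ as a $G$-module. The ring $K[G]$ is local, so an
element of trace $1$ generates this module. Thus the $g\theta$ form a basis
of $A$ over $K[z]$. Let $d\geq1$ bound the degrees of the structure
constants of $A$ in this basis.

Now let $B\to U$ be a flat projective family of curves over a variety, and
$D\subset B$ a relative effective Cartier divisor. Let $f$ be a regular
function on $B\setminus D$ with
\begin{equation}\label{poles}
f,f^2,\dots,f^d\in H^0(B,\OO(D)).
\end{equation}
Pull back $A$ to $(B\setminus D)\times\A^1$ by $z=\lambda f$, where
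$\lambda$ is the coordinate of the second factor. On $B\times\A^1$ put
$\Lambda=\bigoplus_g\OO(-D)\,g\theta$. By (\ref{poles}) we have
$\Lambda\Lambda\subset\Lambda$. Therefore
$$\OO+\Lambda=\OO\oplus\bigoplus_{g\neq1}\OO(-D)\,g\theta$$
is a locally free algebra. We denote its spectrum by $\widetilde B$.

The group $G$ acts on $\widetilde B$ with quotient $B\times\A^1$, and this
remains true after base change over $U\times\A^1$. The ideal $\Lambda$
defines a copy of $D\times\A^1$ in $\widetilde B$, on which $G$ acts
trivially. Over $\lambda=0$ the scheme $\widetilde B$ consists of copies
$B_g$ of $B$, $g\in G$, glued along $D$.

Let $E\subset B\setminus D$ be a second relative effective Cartier divisor
of $B$, possibly empty, on which $f$ is nilpotent. The cover splits over
$E\times\A^1$ into copies $E_g$, $g\in G$.

\begin{pr}\label{deform}
Let $G$ act on a smooth variety $X$. Let $\gamma:B\to X$ be a morphism such
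that $\gamma|_D$ factors through $\Fix(G)$ and
$$H^1(B_u,\gamma^*T_X(-D-E))=0\quad\text{for all }u\in U.$$
Then there are a smooth morphism $T\to U\times\A^1$, a section $\sigma$ of
it over $U\times\{0\}$, and an equivariant morphism
$\Gamma:\widetilde B_T\to X$ such that:

1) $\Gamma=\gamma$ on $D$, and $\Gamma=g\gamma$ on $E_g$;

2) over $\sigma$ we have $\Gamma=g\gamma$ on $B_g$;

3) the relative dimension of $T$ at $\sigma(u)$ is
$\dim H^0(B_u,\gamma^*T_X(-D-E))$, and distinct points of a fibre of $T$
give distinct maps.
\end{pr}

\begin{proof}
Let $H\to U\times\A^1$ be the scheme of equivariant morphisms from the
fibres of $\widetilde B$ to $X$ which satisfy 1). The maps $g\gamma$ agree
on $D$, so they glue to a section $\sigma$ of $H$ over $U\times\{0\}$. Let
$\Gamma_0$ be the map given by $\sigma(u)$. On its source, the ideal of
$D\cup\bigcup E_g$ is $\mathcal J=\bigoplus_g\OO_{B_{g,u}}(-D-E)$. Hence
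$$H^j(\Gamma_0^*T_X\otimes\mathcal J)\cong
K[G]\otimes H^j(B_u,\gamma^*T_X(-D-E))$$
as $G$-modules.

Consider a deformation of $\Gamma_0$ in $H$ over an Artin local ring, and
an extension of that ring, over $U\times\A^1$, with one-dimensional kernel.
Since $X$ is smooth, lifts of the map satisfying 1) exist locally, and they
form a torsor under $\Gamma_0^*T_X\otimes\mathcal J$. This sheaf has
$H^1=0$, so global lifts exist. They form an affine space, with an action
of $G$, under the free $K[G]$-module
$H^0(\Gamma_0^*T_X\otimes\mathcal J)$. A free module has $H^1(G,-)=0$, so
some lift is equivariant.

Thus $H$ is smooth over $U\times\A^1$ at $\sigma(u)$, with relative tangent
space $H^0(\Gamma_0^*T_X\otimes\mathcal J)^G$. Take for $T$ a suitable open
neighbourhood of the section.
\end{proof}

Next we study what happens as $\lambda\to\infty$. Let $F$ be the algebraic
closure of $K((\varpi))$, with its absolute value. For $r\in|F^*|$ let
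$\mathcal H_r$ be the completion of $F(t)$ for the Gauss norm
$|\sum a_jt^j|=\max|a_j|r^j$. A point of a projective $K$-variety with
values in such a field has a \emph{reduction}, with values in the residue
field.

\begin{defi}
Let $W$ be a closed subset of a projective variety $\Pi$. A morphism
$\Phi:\PP^1_F\to\Pi$ \emph{runs along $W$} if, for every $r\in|F^*|$, the
reduction of $\Phi(t)\in\Pi(\mathcal H_r)$ lies in $W$.
\end{defi}

In any characteristic, stable maps of genus $0$ and fixed degree to $\Pi$
form a proper stack with a projective coarse moduli space \cite{ao}. The
stack with one more marked point is its universal curve \cite{bm}.

\begin{pr}\label{limit}
Suppose that a non-constant $\Phi$ runs along $W$. Then the stable limit of
$(\PP^1,0,\infty,\Phi)$ sends the chain of components joining the two
marked points into $W$.
\end{pr}

\begin{proof}
Take the stable model over a finite extension of $K[[\varpi]]$, and a
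component $Z$ of the chain. Contracting all other components gives a smooth
model of $\PP^1$ in which the sections $0$ and $\infty$ are disjoint. This
model has a coordinate $t/c$ with $c\in F^*$. So the generic point of $Z$
is the centre of the Gauss norm with $r=|c|$, and it is mapped into $W$.
\end{proof}

\begin{pr}\label{inertia}
Let $U$ be an affine variety and let $P\in K[U][t,t^{-1}][\xi]$ be monic in
$\xi$. Assume that for every $u\in U$ the discriminant of $P(u,t,\xi)$ is
a non-zero Laurent polynomial in $t$. Then there is $f\in K[U][t,t^{-1}]$
with the following property.

Let $u\in U(F)$, $r\in|F^*|$, and $\lambda\in F$ with $|\lambda|>1$. Let
$L$ be generated over $\mathcal H_r$ by a root of $P(u,t,\xi)$. Put
$L'=L\otimes_{K[z]}A$, where $z=\lambda f(u,t)$. Then $L'$ is a field, and
$G$ acts trivially on its residue field. In particular, every equivariant
morphism from $\Spec L'$ to a projective $G$-variety reduces to a fixed
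point.
\end{pr}

\begin{proof}
Let $u_0=1,u_1,\dots,u_l$ generate $K[U]$. Evaluate them at $u$ and put
$$\rho=\max(|u_0|,\dots,|u_l|,r,r^{-1}).$$
The derivation $\partial=t\,d/dt$ has norm at most $1$ on $\mathcal H_r$,
and it extends to the separable extension $L$. We claim that there is an
integer $\kappa\geq 1$, independent of $u$, $r$ and $L$, such that
\begin{equation}\label{der}
|\partial y|\leq\rho^\kappa|y|\quad\text{for all }y\in L.
\end{equation}

In this paragraph ``bounded'' means bounded by a fixed power of $\rho$. The
coefficients of $P$, and hence its roots $\xi_i$, are bounded. The
coefficients of the discriminant generate the unit ideal of $K[U]$, so its
inverse is bounded. Therefore the elements $(\xi_i-\xi_j)^{-1}$ are
bounded. Differentiating $P(\xi_i)=0$ shows that $\partial\xi_i$ is
bounded. Let $L=\mathcal H_r(\xi_1)$. It is a direct factor of
$\mathcal H_r[\xi]/(P)$. Extend $y$ by zero to the other factors and
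represent it by a polynomial $Q$ with $\deg Q<\deg P$. Then
$|Q(\xi_i)|\leq|y|$ for all $i$. By Lagrange interpolation the coefficients
of $Q$ have norm at most $|y|$ times a bounded factor. Differentiating
$y=Q(\xi_1)$ gives (\ref{der}).

Choose distinct integers $k_0,\dots,k_l>2\kappa$ prime to $p$, and put
$$f=\sum_{i=0}^l u_i^{2\kappa}(t^{k_i}+t^{-k_i}).$$
Then $|\partial f|=|f|\geq\rho^{2\kappa}$. Suppose that the inertia group
of a factor of $L'$ is a proper subgroup of $G$. Then one of the covers
(\ref{as}) becomes unramified over $L$. By Artin--Schreier theory,
$a=R(\lambda f)$ can be written as $y^p-y+b$ with $y,b\in L$ and
$|b|\leq1$. Since $|\lambda f|>1$ and $p\nmid\deg R$, we have
$|\partial a|=|a|>\rho^{2\kappa}$. Also $|y|=|a|^{1/p}>1$. Now (\ref{der})
gives
$$|a|=|\partial b-\partial y|\leq\rho^\kappa|a|^{1/p}<|a|,$$
a contradiction. So the inertia group is $G$, as asserted.
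\end{proof}

The last preliminary is needed only for Theorem \ref{count}. Let
$K=\overline{\FF}_p$ and write
$H^i(V)=H^i_{\text{\'et}}(V,\overline{\mathbb Q}_\ell)$, where
$\ell\neq p$. Define $V$ over some $\FF_q$. Call an eigenvalue of the
geometric Frobenius \emph{divisible} if it is $q$ times an algebraic
integer. Let $h^i(V)\subset H^i(V)$ be the sum of the generalized
eigenspaces of the other eigenvalues. It does not depend on $q$, and it is
functorial in $V$.

We use Deligne's integrality theorem \cite[5.2.2, 5.5.3]{del1}. If the
Frobenius eigenvalues on the stalks of a constructible sheaf are algebraic
integers, so are those on its cohomology with compact supports. The
eigenvalues on $H^i$ of a smooth variety are algebraic integers as well.

\begin{pr}\label{coh}
Let $K=\overline{\FF}_p$.

1) A projective variety $V$ has a finite subset $\Sigma$ such that
$h^i(V)\to h^i(U)$ is injective for all $i$ and all open $U\supset\Sigma$.

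2) Let $\pi:Z\to S$ be a morphism of projective varieties whose fibres have
dimension at most $1$ and have $H^1=0$. If two sections of $\pi$ meet every
fibre in the same connected component, then they induce the same map
$h^i(Z)\to h^i(S)$.

3) Let $S\to\PP^1$ be projective. Let $T\to U\times\A^1$ be smooth, with a
section $\sigma$ over $U\times\{0\}$, and let $\psi:T\to S$ be a morphism
over $\PP^1$. If $\beta\in H^i(S)$ vanishes on the fibre $S_\infty$, then
$(\psi\sigma)^*\beta=0$.
\end{pr}

\begin{proof}
1) By \cite{dj} there is a proper hypercovering $V_\bullet\to V$ by smooth
varieties. Let $\Sigma$ contain the image of one point of each component of
$V_a$, for $a\leq2\dim V$. For these $a$, the preimage $N_a\subset V_a$ of
$N=V\setminus U$ is nowhere dense. Stratify it by smooth varieties. By
purity and integrality, all eigenvalues on $H^b_{N_a}(V_a)$ are divisible
(this is the argument of \cite[Lemma 2.1]{esn}). The descent spectral
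sequence gives the same for $H^i_N(V)$, $i\leq2\dim V$. This group maps
onto the kernel of $H^i(V)\to H^i(U)$.

2) Write $R^j=R^j\pi_*\overline{\mathbb Q}_\ell$. We have $R^1=0$, and the
stalks of $R^2(1)$ are permutation representations. So the eigenvalues on
$H^{i-2}(S,R^2)$ are divisible, and $h^i(Z)$ lies in the image of
$H^i(S,R^0)$. The two sections induce the same map
$R^0\to\overline{\mathbb Q}_\ell$, as one sees on stalks.

3) By proper base change, $\beta$ vanishes over the henselization of
$\PP^1$ at $\infty$. Hence $\psi^*\beta$ vanishes on the geometric generic
fibre $T_{\bar\eta}$ of $T\to\A^1$. The projection $U\times\A^1\to\A^1$ is
locally acyclic \cite[2.16]{del2}, and therefore so is $T\to\A^1$. Thus the
complex of nearby cycles on the fibre $T_0$ is the constant sheaf. It
follows that the restriction $H^i(T)\to H^i(T_0)$ factors through
$H^i(T_{\bar\eta})$.
\end{proof}

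\section{Main Results.}

We begin with affine space.

\begin{theo}\label{affine}
Let $K$ be any algebraically closed field. Let $G$ be a unipotent algebraic
group, not necessarily connected, acting on $K^n$, $n\geq1$. Then every
irreducible component of $\Fix(G)$ is $K$-uniruled.
\end{theo}

\begin{proof}
In characteristic $0$ the group is connected, and \cite[Theorem 3.1]{jl}
applies unless the action is trivial. In characteristic $p$, finitely many
elements of $G$ already have $\Fix(G)$ as their common fixed set. They
generate a nilpotent group of $p$-power exponent, which is finite. So we
may assume that $G$ is a finite $p$-group.

It suffices to find a polynomial curve in $\Fix(G)$ through a given fixed
point $x$. Indeed, we can then extend $K$ and apply this to the geometric
generic point of a component. The curve lies in that component, and
specializing its coefficients gives curves of bounded degree through the
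points of a dense open subset.

The closure of $\{(gv)_{g\in G}:v\in K^n\}$ in $(\PP^n)^{|G|}$ is an
equivariant completion of $K^n$. Its projection to the factor $g=1$ is an
isomorphism over an open set $O\supset K^n$ whose complement in $\PP^n$ has
codimension at least $2$. Let $X$ be the union of the translates of $O$ in
this completion. It is smooth, and $X_\infty=X\setminus K^n$ is an
invariant divisor. Choose a basis $v_1,\dots,v_n$ of $K^n$ such that the
point at infinity in the direction $v_n$ lies in $O$. Define
$\gamma:\PP^1\to O$ by
$$\gamma(t)=x+v_1t^{-d}+v_2t^{-2d}+\dots+v_nt^{-nd}.$$
This is a rational normal curve composed with a map of degree $d$. Hence
$\gamma^*T_X=\OO(d(n+1))^n$. Put $f=t$, $D=d[\infty]$ and
$E=dn[0]=\gamma^*X_\infty$. Then $\gamma|_D=x$ and
$\gamma^*T_X(-D-E)=\OO^n$.

Proposition \ref{deform}, with $U$ a point, gives a connected smooth
$T\to\A^1$ of relative dimension $n$. Fix $\lambda\neq0$ in its image. The
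normalization of $\widetilde B_\lambda$ is $C$. We obtain infinitely many
equivariant maps $\phi:C\to X$ with $\phi(c_\infty)=x$. For each of them
$\phi^*X_\infty\geq\sum E_g$. The degrees of the two sides are constant on
$T$ and agree at $\sigma$, so equality holds. Therefore the coordinates of
all these maps lie in one finite-dimensional space $\mathcal L$ of regular
functions on $C\setminus\{z=0\}$.

The equivariant maps $\phi\in\mathcal L^n$ with $\phi(c_\infty)=x$ thus
form an affine variety of positive dimension. A branch at infinity of a
curve in this variety gives an $F$-point $\phi$ which is not integral.
Expand it in a local parameter $s$ at $c_\infty$:
$$\phi(s)=x+\sum_{j\geq1}a_js^j,\qquad a_j\in F^n.$$
The $|a_j|$ are bounded, and one of them exceeds $1$. Choose $c\in F$ with
$\max_j|a_jc^j|=1$. Then $|c|<1$, and the series $\phi(c\tau)$ reduces to a
non-constant polynomial $\bar\phi(\tau)$ with $\bar\phi(0)=x$.

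A $p$-group has no non-trivial character over $K$, so $g(s)=s+O(s^2)$ for
every $g\in G$. Hence $g(c\tau)/c$ reduces to $\tau$. Reducing the identity
$g(\phi(c\tau))=\phi(g(c\tau))$, we get $g(\bar\phi(\tau))=\bar\phi(\tau)$.
So $\bar\phi$ is the required curve.
\end{proof}

\begin{re}\label{solv}\rm
The conjecture of \cite{jl} needs some hypothesis on the group. Let
$h:K^m\to K^k$ be a non-zero polynomial map. The group $K\rtimes K^*$ acts
effectively on $K^m\times K^k$ by $(x,y)\mapsto(x,ay+bh(x))$, where
$a\in K^*$, $b\in K$. Its fixed set is $h^{-1}(0)\times\{0\}$, which can be
any affine variety.
\end{re}

We turn to projective varieties. Again $G$ is a finite $p$-group and $K$
has characteristic $p$.

\begin{theo}\label{chains}
Let $G$ act on a projective variety $X$. If two fixed points $x,y$ lie on a
very free curve in the smooth locus of $X$, then they are joined by a
connected chain of rational curves in $\Fix(G)$. If $X$ is smooth and
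separably rationally connected, then $\Fix(G)$ is non-empty, connected and
rationally chain connected.
\end{theo}

\begin{proof}
We may assume $x\neq y$. Let $\gamma_1$ be very free with $\gamma_1(0)=x$
and $\gamma_1(\infty)=y$. Take $f$ from Proposition \ref{inertia}, with $U$
a point and $P=\xi$. Choose $N$ such that $D=N[0]+N[\infty]$ satisfies
(\ref{poles}), and put $\gamma(t)=\gamma_1(t^{2N})$. Then $\gamma|_D$
factors through $\{x,y\}$, and $\gamma^*T_X(-D)$ is a sum of line bundles
of non-negative degree.

Apply Proposition \ref{deform} to the smooth locus of $X$, with
$E=\emptyset$. The morphism $T\to\A^1$ is dominant, so $T$ has an $F$-point
with $\lambda=1/\varpi$. At this point $\Gamma$ descends to a morphism
$\Phi:\PP^1_F\to X/G$, which sends $0$ and $\infty$ to the images of $x$
and $y$. By Proposition \ref{inertia} it runs along the image $W$ of
$\Fix(G)$. By Proposition \ref{limit} the images of $x$ and $y$ are joined
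by a chain of rational curves in $W$. The map $\Fix(G)\to W$ is a finite
universal homeomorphism, and a curve purely inseparable over a rational
curve is rational. So the chain lifts to $\Fix(G)$.

For the last assertion it remains to recall Koll\'ar's proof that
$\Fix(G)\neq\emptyset$. By \cite{djs}, a smooth projective geometrically
separably rationally connected variety over $K(z)$ has a rational point.
Applied to the generic fibre of $(X\times C)/G\to\PP^1$, this gives an
equivariant morphism $C\to X$. The image of $c_\infty$ is fixed.
\end{proof}

\begin{co}
Let $g$ be a birational automorphism of $\PP^n$, $n\geq2$, of order
$p^a>1$. Every irreducible hypersurface $H$ on which $g$ restricts to the
identity is uniruled.
\end{co}

\begin{proof}
We may assume that $K$ is uncountable. Let $G=\langle g\rangle$, and let
$X\subset(\PP^n)^{|G|}$ be the closure of the joint graph of its elements.
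As above, $G$ acts on $X$, and $X\to\PP^n$ is an isomorphism over an open
set $O$ with complement of codimension at least $2$. The closure of
$H\cap O$ in $X$ is a component of $\Fix(G)$. Take general points
$x,y\in H$. A general conic through them lies in $O$ and is very free. By
Theorem \ref{chains}, $x$ lies on a rational curve in $\Fix(G)$. Since $x$
belongs to no other component, this gives a rational curve in $H$ through
$x$.
\end{proof}

\begin{re}\rm
Theorem \ref{chains} fails for groups of order prime to $p$, as
$t\mapsto-t$ on $\PP^1$ shows for odd $p$. It also fails without
separability. Here is an example of the type studied in \cite{dk},
\cite{il}. Let $p=2$, and let $X$ be the minimal elliptic surface
$y^2+t^2xy+y=x^3$ over the $t$-line. It is unirational, because
$K(X)\subset K(x^{1/2},y^{1/2})$. Translation by the $2$-torsion section
$(t^{-2},t^{-3})$ is an involution of $X$. It fixes the smooth
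supersingular fibre $t=0$ pointwise, so its fixed set has a component of
genus one.
\end{re}

Rational chain connectedness of a singular variety does not determine its
number of points modulo $q$: a triangle of lines has $3q$ points. To count
fixed points we carry out the preceding construction in a family.

\begin{theo}\label{count}
Let $X$ be a smooth projective variety over $\FF_q$ which is geometrically
separably rationally connected. Let a finite $p$-group $G$, where
$p\mid q$, act on $X$ over $\FF_q$. Then for every $i>0$ each eigenvalue of
Frobenius on $H^i(\Fix(G))$ is $q$ times an algebraic integer, and
$$\#\Fix(G)(\FF_q)\equiv1\pmod q.$$
\end{theo}

\begin{proof}
We work over $K=\overline{\FF}_q$ and assume $n=\dim X>0$. Put $V=\Fix(G)$.
It is non-empty and connected by Theorem \ref{chains}. By the trace formula
it suffices to show that $h^i(V)=0$ for $i>0$. Fix $y\in V$ and take
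$\Sigma\subset V$ from Proposition \ref{coh}. Below, $U$ is an affine open
neighbourhood of $\Sigma$ in $V$, which we shrink whenever necessary.

\smallskip
\emph{Step 1.} We construct a finite flat morphism $B\to U\times\PP^1$ of
some degree $m$, \'etale over $t=\infty$, a morphism $\gamma_1:B\to X$ and
an integer $k>0$ such that:

(a) for $u\in U$, the fibres of $B_u$ over $t=0$ and $t=\infty$ push
forward to the cycles $k[u]+(m-k)[y]$ and $m[y]$;

(b) for $u\in\Sigma$, there is a generically surjective map from a sum of
copies of $\OO(1)$ to $\gamma_1^*T_X$ on $B_u$.

\noindent Here $\OO(1)$ is pulled back from $\PP^1$.

The scheme of very free curves sending $\infty$ to $y$ is smooth over $X$
by evaluation at $0$. Hence there are a dense open set
$X^\circ=\{\delta\neq0\}$, where $\delta$ is a homogeneous form, a
connected finite \'etale cover $Y^\circ\to X^\circ$ of some degree $k$, and
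a family of very free curves $s:Y^\circ\times\PP^1\to X$ such that $s(w,0)$
is the image of $w$ and $s(w,\infty)=y$. After shrinking $X^\circ$, the
cover is given by one monic equation. Clearing denominators extends it to a
finite flat morphism $Y\to X$. In homogeneous coordinates write
\begin{equation}\label{spray}
s(w,\tau)=\Big[\sum_js_j(w)\tau^j\Big],
\end{equation}
where $s_0$ is the vector of coordinates of $Y\to X$. Choose $M\geq1$ such
that all $\delta^{M-1}s_j$ are regular on $Y$.

Let $\nu:X\to\PP^n$ be a general linear projection. It is finite and flat.
For $x\in\Sigma$ it is \'etale at $x$, and
$\nu^{-1}(\nu(x))\setminus\{x\}\subset X^\circ$. Let $o\in\PP^n$ be
general. Let $U\times\PP^1\to\PP^n$ parametrize the lines from $\nu(u)$, at
$t=0$, to $o$, at $t=\infty$. Put
$$B=(U\times\PP^1)\times_{\PP^n}Y.$$
It is finite and flat over $U\times\PP^1$ and \'etale over $t=\infty$. In
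particular the curves $B_u$ are reduced. The divisor
$\Delta=\{\delta=0\}\subset B$ misses $t=\infty$, so it is finite over $U$.
Since $\nu$ is \'etale along $U$, the fibre over $t=0$ is a disjoint union
$B'\sqcup B''$ with $B'=U\times_XY$. After shrinking $U$, the set
$Z=B''\cup\{t=\infty\}$ is disjoint from $\Delta\cup B'$.

For $e\gg0$ the ideals of $M\Delta+B'$ and of $Z$, twisted by $\OO(e)$, are
globally generated. Choose general sections $h_0$ and $h_1$ of these two
sheaves. They have no common zero over $\Sigma$, and so none over $U$ after
shrinking. We get a morphism $h=h_0/h_1:B\to\PP^1$. Put
$\gamma_1=s(w,h)$, where $w:B\to Y$ is the projection. By (\ref{spray}) and
the choice of $M$, this map is regular along $\Delta$ as well. On the
points of $\Delta\cup B'$ it agrees with the projection $B\to X$, and it
sends $Z$ to $y$. This proves (a).

For $u\in\Sigma$, let $Q\subset B_u\times\PP^1\times X$ be the closure of
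the graph of $s$ over $B_u\setminus\Delta$. Let $\mathcal E$ be the
pull-back of $\OO_{\PP^1}(-1)\boxtimes T_X$ to $Q$, and $\mathcal F$ its
direct image on $B_u$. These do not depend on $h$. The curves $s(w,\cdot)$
are very free, so $\mathcal F$ generates $\mathcal E$ away from $\Delta$.
Restriction to the section $(\mathrm{id},h,\gamma_1)$ of $Q\to B_u$ gives a
generically surjective map $\mathcal F(e)\to\gamma_1^*T_X$. Thus (b) holds
if $e$ was chosen so large that $\mathcal F(e-1)$ is globally generated for
each $u\in\Sigma$.

\smallskip
\emph{Step 2.} We deform this family equivariantly. Choose $t_0\in K^*$
over which the curves $B_u$, $u\in\Sigma$, are \'etale. Choose a regular
function on $B\setminus\{t=0,\infty\}$ which separates the points over
$\Sigma\times\{t_0\}$, and let $P$ be its characteristic polynomial over
$K[U][t,t^{-1}]$. After shrinking $U$, it satisfies the hypothesis of
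Proposition \ref{inertia}. Let $f$ be the resulting function. Its property
persists when $U$ is shrunk further. Let $D$ be a multiple of
$\{t=0\}+\{t=\infty\}$ satisfying (\ref{poles}).

Let $\Fr$ be the Frobenius endomorphism of $X$ relative to $\FF_q$, and put
$\gamma=\Fr^a\circ\gamma_1$ with $a\gg0$. By (a), $\gamma_1$ maps the
support of $D$ into $V$, so $\gamma|_D$ factors through $V$. By (b), for
$u\in\Sigma$ the group $H^1(B_u,\gamma^*T_X(-D))$ is a quotient of a sum of
copies of $H^1(B_u,\OO(q^a)(-D))=0$. By semicontinuity we may assume that
it vanishes for all $u\in U$. Proposition \ref{deform}, with
$E=\emptyset$, now gives $T$, $\sigma$ and $\Gamma$.

The map $\Gamma$ descends to $B_T\to X/G$. Embed $X/G$ in a projective
space and regard its points as linear forms. The norm along
$B_T\to T\times\PP^1$ defines a morphism
$$\Phi:T\times\PP^1\to\Pi$$
to the projective space of forms of degree $m$. Its value at a point is the
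product of the linear forms given by the fibre, counted with multiplicity.
By (b) it is non-constant on $\{\sigma(u)\}\times\PP^1$ for $u\in\Sigma$.
After shrinking $U$ and $T$ it is non-constant on every fibre over $T$.

Let $W\subset\Pi$ be the image of $V^m$. The map from the symmetric power
$V^m/\mathfrak S_m$ to $W$ is a finite universal homeomorphism, so
$H^i(W)=H^i(V^m)^{\mathfrak S_m}$. Take an $F$-point of $T$ over
$(u,\lambda)$ with $|\lambda|>1$. The fibre of $B_u$ over $\mathcal H_r$ is
$\Spec\mathcal H_r[\xi]/(P)$. By Proposition \ref{inertia}, the images in
$X/G$ of all its points reduce into the image of $V$. Reduction commutes
with products of forms. Hence $\Phi$ runs along $W$ at every such
$F$-point.

\smallskip
\emph{Step 3.} We pass to $\lambda=\infty$. Let $\overline M_j$ be the
coarse space of $j$-pointed stable maps of genus $0$ to $\Pi$, of the
finitely many degrees which occur. The family $(\PP^1,0,\infty,\Phi)$ and
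the function $\lambda$ define $\psi:T\to\overline M_2\times\PP^1$. Let $S$
be the closure of its image. Since $\Gamma=\gamma$ on $D$, evaluation at
the two marked points gives morphisms $e_0,e_\infty:S\to W$.

Let $\alpha\in h^i(V)$ with $i>0$. Put
$$\alpha'=\sum_{j=1}^m\mathrm{pr}_j^*\alpha\in h^i(W),\qquad
\beta=e_0^*\alpha'-e_\infty^*\alpha'\in H^i(S).$$
Let $\mathcal Z\subset\overline M_3\times_{\overline M_2}S_\infty$ be the
reduced preimage of $W$ under evaluation at the third point. The two marked
points give sections of $\mathcal Z\to S_\infty$. Up to a finite bijective
morphism, each fibre is the quotient by a finite group of a closed subset
of a tree of projective lines. So the fibres have $H^1=0$.

Every closed point of $S_\infty$ is the reduction of the image of an
$F$-point of $T$ with $|\lambda|>1$. By Step 2 and Proposition \ref{limit},
the two sections meet each fibre in the same connected component. Part 2)
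of Proposition \ref{coh}, applied to the pull-back of $\alpha'$ to
$\mathcal Z$, shows that $\beta$ vanishes on $S_\infty$. Part 3) then gives
$(\psi\sigma)^*\beta=0$.

On the other hand, by (a) the map $e_\infty\psi\sigma$ is constant, and
$e_0\psi\sigma$ sends $u$ to $k[\Fr^au]+(m-k)[\Fr^ay]$. Hence
$$0=(\psi\sigma)^*\beta=k\,\big((\Fr^a)^*\alpha\big)|_U.$$
By part 1) of Proposition \ref{coh} we get $(\Fr^a)^*\alpha=0$. Frobenius
acts bijectively on cohomology, so $\alpha=0$.
\end{proof}

Theorems \ref{affine} and \ref{count} suggest an affine counterpart of the
congruence, which we have not proved.

\vspace{2mm}\noindent{\bf Conjecture.} {\it Let $G$ be a finite $p$-group
of polynomial automorphisms of $\A^n$ over $\FF_q$, where $n\geq1$ and
$p\mid q$. Then the number of fixed points of $G$ in $\FF_q^n$ is divisible
by $q$.}

\end{document}
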